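\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
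\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Rigidity of completed cohomology]{Rigidity of completed cohomology and Selmer classes from points on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a closed subspace of the completed cohomology of a Shimura curve which is stable under a compact open subgroup at $p$ and the Hecke operators away from $p$ is, up to a cotorsion quotient, stable under the whole $p$-adic group. We deduce that the $p$-adic Abel--Jacobi map at any fixed non-CM algebraic point is injective for almost all automorphic representations. This gives lower bounds for Bloch--Kato Selmer groups which do not depend on the root number.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a totally real field and $D/F$ a quaternion algebra, split at exactly one infinite place and at all places above $p$. Let $G/\Q$ be the adjoint group attached to $D^\times$. The completed cohomology \cite{Eme} of the associated Shimura curves is a Banach representation of $G(\Q_p)$. Newton \cite{New} used completed cohomology to construct a $p$-adic Jacquet--Langlands correspondence. He also showed that its non-Eisenstein parts are cofree over a small compact open subgroup $K$ at $p$, modulo global units. So the action of $K$ remembers only a rank, and closed $K$-stable subspaces are very plentiful.

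Our first aim is to show that the Hecke operators \emph{away from} $p$ restore the information lost in restricting to $K$. Our second is to apply this to a problem in which only $K$ acts: the non-vanishing of Abel--Jacobi classes at a fixed algebraic point. The results are as follows.

\subsection{Rigidity}
Let $N$ be a closed subspace of completed cohomology which is stable under $K$ and almost all Hecke operators $T_v$. We prove that \emph{$N$ contains a closed $G(\Q_p)$-stable subspace $N^\flat$ such that the dual of $N/N^\flat$ is torsion over the Iwasawa algebra of $K$} (Theorem \ref{rigid}, Corollary \ref{rigidcurve}). In particular, if $N$ is cofree then it is $G(\Q_p)$-stable. There is no hypothesis on residual representations or on the decomposition of $p$ in $F$, and the theorem also applies to definite unitary groups of higher rank. One consequence is that a $p$-adic Jacquet--Langlands map between completed cohomologies which commutes with $K$ and the $T_v$ automatically commutes with $G(\Q_p)$ (Corollary \ref{JL}).

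\subsection{Selmer classes}
Let $x$ be a non-CM point of the Shimura curve of level $U$, defined over a number field $L$. For a cuspidal representation $\pi$ of weight $k$, with Galois representation $r_\pi$, there is an Abel--Jacobi map
$$\AJ_x:\pi^U\longrightarrow H^1_f(L,r_\pi^\vee\otimes W_k(x)),$$
where $W_k(x)$ is the stalk at $x$ of the weight $k$ coefficient sheaf. We prove that, \emph{for every such $x$, the map $\AJ_x$ is injective for a set of $\pi$ of density one}, the $\pi$ being ordered by weight (Theorem \ref{main}). If $F=\Q$ and $p$ is odd, the number of exceptions in each weight is bounded.

For example, let $A/L$ be any non-CM elliptic curve with a cyclic $L$-rational isogeny of degree $n\ge1$, and let $p$ be odd. For all but a bounded number of the level one cuspidal eigenforms $f$ in each weight $k$,
$$\dim H^1_f\big(L,V_f\otimes\Sym^{k-2}(V_pA)(1)\big)\ \ge\ \#\{\text{divisors of }n\}$$
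(Corollary \ref{ell}). These representations are irreducible and symplectic. When $L=\Q$ and $4\mid k$ their root number is $+1$, so parity predicts no Selmer classes at all.

We do not prove that the set of exceptions is finite, and the constants in our bounds are not made explicit.

\subsection{Earlier work and methods}
The universal extensions behind $\AJ_x$ are well known on modular curves; see for example \cite{HM}. At CM points they give the classes of generalised Heegner cycles \cite{BDP}. In weight two the analogous objects are the images of an isogeny class in modular abelian varieties, studied by Buium--Poonen \cite{BP}, Wuthrich \cite{Wut} and Baldi \cite{Bal}. A single non-CM point in higher weight is not covered by these results, nor by arguments about the very general fibre.

The proof of rigidity uses deep principal series types, as in \cite{Roc}. For $\GL_2$ the vectors we use are essentially Nelson's $p$-adic microlocal lifts \cite{Nel}, and Proposition \ref{local} is an algebraic counterpart of their approximate invariance under the diagonal torus. These vectors account for a positive proportion of the invariants under a suitable sequence of subgroups, and an estimate going back to Harris \cite{Har} shows that they detect ranks of Iwasawa modules. Subgroups of a similar shape were used by Marshall \cite{Mar} to bound multiplicities.

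For the application, we place the kernels of all the maps $\AJ_x$ inside one closed subspace of completed cohomology. If this subspace were large, rigidity would produce torsion relations in weight two along the whole $p$-power Hecke orbit of $x$, contradicting Raynaud's theorem (the Manin--Mumford conjecture). The bound in individual weights also uses a theorem of Fu \cite{Fu}.

\section{Preliminaries}
\subsection{Groups and Banach representations}\label{setup}
Let $E/\Q_p$ be a finite extension, with ring of integers $\OO$, uniformiser $\varpi$, residue field $\F$ and algebraic closure $\Eb$. Let $(F_v)$ be a finite family of finite extensions of $\Q_p$, with rings of integers $\OO_v$, uniformisers $\varpi_v$ and residue cardinalities $q_v$. For each $v$ let $\mathbf{H}_v\to\mathbf{G}_v$ be a central isogeny of split reductive groups over $\OO_v$, with root system $\Phi_v$. We assume that $\mathbf{H}_v$ has simply connected derived group and that
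$$q_v>|\Phi_v|/2.$$
For Shimura curves we only need $\SL_2\to\PGL_2$, where this inequality always holds.

Put $\cG=\prod_v\mathbf{G}_v(F_v)$ and let $\cT\subset\cG$ be the product of the standard split maximal tori. The conjugates of $\cT$ generate $\cG$. For $m\ge2$ let $K_m$ be the principal congruence subgroup of level $p^m$ in $\prod_v\mathbf{H}_v(\OO_v)$. It is a uniform pro-$p$ group, of dimension $\delta$ say, and we identify it with its image in $\cG$, which is open.

Let $K=K_c$ for some $c\ge2$, and let $\Lambda=\OO[[K]][1/p]$, a Noetherian domain. By \cite{ST}, the functor $N\mapsto N^\vee$ is an anti-equivalence between admissible Banach representations of $K$ and finitely generated $\Lambda$-modules. The \emph{corank} $r(N)$ is the rank of $N^\vee$, and $N$ is \emph{cotorsion} if $r(N)=0$.

Replacing $K$ by $K_{c'}$, with $c'\ge c$, multiplies ranks by the index. The torsion submodule of $N^\vee$ for the smaller group is $K$-stable, so it equals the torsion submodule for $K$. We write $N^\flat\subset N$ for its annihilator. Thus $N^\flat$ is the smallest closed subspace $N'\subset N$, stable under some open subgroup, for which $N/N'$ is cotorsion. For every such $N'$ we have
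\begin{equation}\label{flat}
(N')^\flat=N^\flat.
\end{equation}

\begin{lemma}\label{harris}
Let $N$ be cotorsion, with $K$-stable unit ball $N^0$. For $m\ge c$ and open subgroups $H\subset K_m$ we have
$$\dim_E N^H\le\dim_\F(N^0/\varpi)^H=O(p^{-m}[K:H]),$$
with a constant independent of $m$ and $H$.
\end{lemma}
\begin{proof}
The first inequality is clear. The $\OO$-dual of $N^0$ is a finitely generated torsion $\OO[[K]]$-module with no $\varpi$-torsion, so each of its generators is killed by an element which is non-zero mod $\varpi$. Hence the dual of $N^0/\varpi$ is a quotient of a finite sum of modules $\Omega/\Omega a$, where $\Omega=\F[[K]]$ and $a\ne0$.

The graded ring of $\Omega$ for its maximal ideal $\mathfrak m$ is a polynomial ring in $\delta$ variables, and $\mathfrak m^{\delta p^{m-c}}$ maps to zero in $\F[K/K_m]$. Therefore
$$\dim(N^0/\varpi)^{K_m}=O(p^{m(\delta-1)})=O(p^{-m}[K:K_m]).$$
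Finally, the $K_m$-module $\F[K_m/H]$ is a successive extension of $[K_m:H]$ trivial modules. So $\dim(N^0/\varpi)^H\le[K_m:H]\dim(N^0/\varpi)^{K_m}$.
\end{proof}

\subsection{Principal series types}
Let $T_m\subset K_m$ be the congruence subgroup of level $p^m$ in the product of the standard tori of the $\mathbf{H}_v$. For $m>c$ put $J_m=T_cK_m$. The group $K_m/K_{2m}$ is abelian, and its root decomposition is $T_c$-stable. So the torus component in the Iwahori factorisation defines a surjective homomorphism
$$J_m\longrightarrow T_c/T_{2m}.$$
Its kernel $H_m$ lies between $K_{2m}$ and $K_m$.

We call a character $\chi:T_c/T_{2m}\to\Eb^\times$ \emph{generic} if $\chi\circ\alpha^\vee$ is non-trivial on $1+p^{2m}\varpi_v^{-1}\OO_v$ for all $v$ and all $\alpha\in\Phi_v$. For each $v$, this asks that a linear form on the Lie algebra of the torus over the residue field avoid at most $|\Phi_v|/2$ hyperplanes. (The coroots are non-zero mod $p$ because the derived group is simply connected.) So the generic characters form a proportion $\theta>0$ of all characters, and $\theta$ is independent of $m$. For a representation $N$ of $K$ over $E$ we put
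$$N\langle m\rangle=\bigoplus_{\chi\text{ generic}}(N\otimes_E\Eb)^{J_m,\chi}\ \subset\ N^{H_m}\otimes_E\Eb.$$

\begin{lemma}\label{count}
If $N$ is an admissible Banach representation of $K$, then
$$\dim N\langle m\rangle=\big(\theta\, r(N)+O(p^{-m})\big)[K:H_m].$$
\end{lemma}
\begin{proof}
For the space of continuous functions $\mathscr C(K,E)$ the dimension is exactly $\theta[K:H_m]$. Let $r=r(N)$. There are maps $\Lambda^r\to N^\vee$ and $N^\vee\to\Lambda^r$ with torsion cokernels. Their duals are maps $N\to\mathscr C(K,E)^r$ and $\mathscr C(K,E)^r\to N$ with cotorsion kernels. The functor $N\mapsto N\langle m\rangle$ is left exact, so Lemma \ref{harris} gives both the upper and the lower bound.
\end{proof}

\begin{proposition}\label{local}
Let $t\in\cT$, and let $m$ be sufficiently large in terms of $c$ and $t$. Let $\chi$ be generic and let $\pi$ be an irreducible smooth representation of $\cG$ over $\Eb$. Then there is $\xi\in\Eb[K]$ such that $tw=\xi w$ for all $w\in\pi^{J_m,\chi}$.
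\end{proposition}
\begin{proof}
Everything factors over $v$, so we may assume there is a single $v$. Let $a=\mathrm{val}_v(p^m)$ and write $u_\alpha$ for the root homomorphisms. Choose $t_0\in\cT$ with $\mathrm{val}_v\,\alpha(t_0)<0$ for all positive $\alpha$. Let $B$ bound all the numbers $|\mathrm{val}_v\,\alpha(t)|$ and $|\mathrm{val}_v\,\alpha(t_0)|$.

For $f:\Phi_v\to\Z$ with $f(-\alpha)=-f(\alpha)$ and $|f|\le B$, let $\pi[f]$ be the space of vectors on which $T_c$ acts by $\chi$ and which are fixed by $u_\alpha(\varpi_v^{a+f(\alpha)}\OO_v)$ for all $\alpha$. All these root groups lie in $K$, as $m$ is large. We have $\pi[0]=\pi^{J_m,\chi}$ and $t\pi[0]=\pi[f_t]$, where $f_t(\alpha)=\mathrm{val}_v\,\alpha(t)$.

\emph{Step 1: the spaces $\pi[f]$ are related by bijections given by elements of $\Eb[K]$.} Suppose $f'$ is obtained from $f$ by lowering $f(\alpha)$ by one and raising $f(-\alpha)$ by one. Put $b=a+f(\alpha)$, and for $w\in\pi[f]$ define
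$$A_\alpha w=q_v^{-1}\sum_{r\in\varpi_v^{b-1}\OO_v/\varpi_v^b\OO_v}u_\alpha(r)w.$$
For $r\in\varpi_v^{b-1}\OO_v$ and $s\in\varpi_v^{2a-b}\OO_v$ we have $rs\in\varpi_v^{2a-1}\OO_v$, and a calculation in $\SL_2$ gives
$$u_{-\alpha}(s)u_\alpha(r)=u_\alpha\Big(\frac r{1+rs}\Big)\,\alpha^\vee(1+rs)^{-1}\,u_{-\alpha}\Big(\frac s{1+rs}\Big).$$
Since $r/(1+rs)\equiv r\bmod\varpi_v^b$, it follows that
\begin{equation}\label{heis}
u_{-\alpha}(s)u_\alpha(r)w=\chi(\alpha^\vee(1+rs))^{-1}u_\alpha(r)w.
\end{equation}
In particular $A_\alpha w$ is fixed by $u_{-\alpha}(\varpi_v^{2a-b+1}\OO_v)$. It is also fixed by the required subgroups for $\beta\ne\pm\alpha$. Indeed their commutators with $u_\alpha(r)$ lie in root groups of depth at least $2a-2B$, which fix $w$. Finally $T_c$ normalises the group over which we average. So $A_\alpha$ maps $\pi[f]$ to $\pi[f']$.

The same construction for $-\alpha$ gives $A_{-\alpha}:\pi[f']\to\pi[f]$. By genericity, the character of $s$ in \eqref{heis} is non-trivial unless $r\in\varpi_v^b\OO_v$. Hence $A_{-\alpha}A_\alpha=q_v^{-1}$, and by symmetry $A_\alpha A_{-\alpha}=q_v^{-1}$. Any $f$ can be reached from $0$ by such moves, which proves Step 1.

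\emph{Step 2: $\dim\pi[0]\le1$.} Let $\mathcal U$ be the unipotent radical of the positive Borel subgroup and put $\mathcal U_j=t_0^j(\mathcal U\cap K_m)t_0^{-j}$. These groups increase and exhaust $\mathcal U$. Let $e_j$ denote averaging over $\mathcal U_j$.

We can pass from $0$ to $f_{t_0}$ using only the $A_\alpha$ with $\alpha$ positive. Their composite is an average of elements of $\mathcal U_1$ with $\mathcal U_1$-invariant image, so it is $e_1$. Thus $e_1:\pi[0]\to t_0\pi[0]$ is bijective. Conjugating by powers of $t_0$ and composing, we see that every $e_j$ is injective on $\pi[0]$. So $\pi[0]$ injects into the $\chi$-eigenspace of $T_c$ on the Jacquet module $\pi_{\mathcal U}$.

If $\pi_{\mathcal U}\neq0$ then $\pi$ embeds in a principal series, induced from a character $\mu$ say. Then $\pi_{\mathcal U}|_{T_c}$ is contained in the sum of the characters $\mu^\omega|_{T_c}$, with $\omega$ running over the Weyl group. It is therefore enough to show that no $\omega\ne1$ fixes $\chi$.

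The fixed space of $\omega$ is an intersection of root hyperplanes. So the image of $\omega-1$ on the cocharacter lattice contains $n\alpha^\vee$ for some root $\alpha$ and some $n\ge1$, both independent of $m$. If $\omega$ fixed $\chi$, then $\chi\circ\alpha^\vee$ would be trivial on the $n$-th powers in $1+p^c\OO_v$. For large $m$ this contradicts genericity.

Now $t$ and the element of $\Eb[K]$ given by Step 1 are two bijections $\pi[0]\to\pi[f_t]$. By Step 2 they differ by a scalar.
\end{proof}

\section{Shimura curves and their algebraic points}
\subsection{Notation}
Let $F$, $D$ and $G$ be as in the introduction, and put $d=[F:\Q]$. We allow $D=M_2(\Q)$. We identify $G(\Q_p)$ with $\prod_{v\mid p}\PGL_2(F_v)$ and use the notation of Section \ref{setup} with $\mathbf H_v=\SL_2$, so that $\delta=3d$. We assume that $E$ contains all conjugates of $F$, and fix an isomorphism $\Eb\cong\C$. The absolute Galois group of a number field $L$ is written $G_L$.

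For a compact open subgroup $U\subset G(\A_f)$ let $M(U)/F$ be the canonical model of
$$G(\Q)\backslash(\C-\R)\times G(\A_f)/U.$$
Its geometric components are described by the reduced norm and are permuted transitively by $G_F$ \cite[\S1.2]{Car1}. We call $U$ \emph{small} if all the groups $G(\Q)\cap hUh^{-1}$ are torsion free. This holds for $U=K_cU^p$, with any tame level $U^p$. Cohomology of curves will always mean \'etale cohomology over $\Fb$.

A \emph{weight} is a tuple $k=(k_1,\dots,k_d)$ of even integers $\ge2$. It gives a self-dual representation
$$W_k=\bigotimes_{i=1}^d\big(\Sym^{k_i-2}\otimes\det{}^{1-k_i/2}\big)$$
of $G(\Q_p)$ over $E$, and a lisse sheaf $\WW_k$ on $M(U)$ for small $U$. Writing $H^1_\cusp$ for the image of $H^1_c$ in $H^1$, we have \cite{Car2}
\begin{equation}\label{decomp}
H^1_\cusp(M(U),\WW_k)\otimes_E\Eb=\bigoplus_\pi\pi^U\otimes r_\pi.
\end{equation}
Here $\pi$ runs over the finite parts of the infinite-dimensional cuspidal representations of $G$ of weight $k$, and $r_\pi$ is a two-dimensional representation of $G_F$. Its determinant is the inverse cyclotomic character, which we call $\epsilon$.

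\subsection{The Abel--Jacobi map}
Let $L/F$ be finite and $x\in M(U)(L)$. Choose a point $\tilde x$ above $x$ in the tower $\varprojlim_{U'}M(U')(\Fb)$, represented by $(z,h)\in(\C-\R)\times G(\A_f)$. We assume throughout that $x$ is not a CM point, that is, $z$ has trivial stabiliser in $G(\Q)$. Then $\tilde x$ has trivial stabiliser in $G(\A_f)$, and the rule $\sigma\tilde x=\tilde x\rho_x(\sigma)$ defines a continuous homomorphism $\rho_x:G_L\to U$. We let $\rho_{x,p}$ be its component at $p$ and put $W_k(x)=W_k\circ\rho_{x,p}$.

Our Shimura datum is the adjoint of a unitary datum of PEL type (\cite[\S6]{Del}, \cite[\S2]{Car1}), and a $G(\A_f)$-translate of $\tilde x$ lifts to the unitary tower. This gives the following standard fact.
\begin{quote}
$(*)$ There is an abelian variety $A_x$ over a finite extension $L'/L$ such that $\Ad\circ\rho_{x,p}|_{G_{L'}}$ is a direct summand of $\End(V_pA_x)$.
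\end{quote}

Suppose $k\ne(2,\dots,2)$. Choose a small open normal subgroup $U'\subset U$ and let $Z\subset M(U')$ be the fibre over $x$. The sheaf $\WW_k$ has no global sections. Taking $U/U'$-invariants in the relative cohomology sequence therefore gives an exact sequence of $G_L$-representations
\begin{equation}\label{rel}
0\to W_k(x)\to H^1(M(U'),Z;\WW_k)^{U/U'}\to H^1(M(U'),\WW_k)^{U/U'}\to0.
\end{equation}
By \eqref{decomp}, a vector $w\in\pi^U$ gives a map from $r_\pi$ to the last term (tensored with $\Eb$). We define
$$\AJ_x(w)\in\Ext^1_{G_L}(r_\pi,W_k(x)\otimes\Eb)=H^1(L,r_\pi^\vee\otimes W_k(x))$$
to be the class of the pullback of \eqref{rel}. It is linear in $w$ and independent of $U'$. If we shrink $U$, replace $x$ by the corresponding image of $\tilde x$ and enlarge $L$, then $\AJ_x(w)$ is replaced by its restriction.

\begin{proposition}\label{selmer}
The image of $\AJ_x$ lies in the Bloch--Kato Selmer group $H^1_f(L,r_\pi^\vee\otimes W_k(x))$.
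\end{proposition}
\begin{proof}
Put $\mathcal V=r_\pi^\vee\otimes W_k(x)$, so that $\mathcal V\cong\mathcal V^\vee(1)$. At every finite place, including those above $p$, the Weil--Deligne representation of $r_\pi$ is pure of weight $1$, in the sense of the weight--monodromy conjecture (\cite[Theorem 2]{Sai2}, and \cite{Sai1} for $F=\Q$). That of $W_k(x)$ is pure of weight $0$. This follows from $(*)$ and purity for abelian varieties, since $W_k$ is a summand of a tensor power of $\Ad$.

So $\mathcal V$ is pure of weight $-1$ at each finite place $\mathfrak l$ of $L$, and Frobenius does not have the eigenvalue $1$ on the kernel of monodromy. If $\mathfrak l\nmid p$, local duality and the Euler characteristic formula give $H^1(L_{\mathfrak l},\mathcal V)=0$. If $\mathfrak l\mid p$ we get $H^1_f(L_{\mathfrak l},\mathcal V)=H^1_g(L_{\mathfrak l},\mathcal V)$ by \cite[\S3]{BK}.

It remains to see that our extensions are de Rham. The preimage of $H^1_\cusp$ in $H^1(M(U'),Z;\WW_k)$ is a quotient of $H^1_c(M(U')-Z,\WW_k)$. The sheaf $\WW_k$ is de Rham \cite[Theorem 1.2]{LZ}, and the compactly supported cohomology of a de Rham sheaf on a smooth variety is de Rham \cite[Theorem 1.1]{LLZ}.
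\end{proof}

\section{Completed cohomology}
\subsection{The rigidity theorem}
We first return to the generality of Section \ref{setup}.

\begin{definition}
A \emph{Hecke representation} is an admissible Banach representation $V$ of $\cG$, together with a commutative $E$-algebra $\T$ of continuous $\cG$-endomorphisms, for which there is a space $V_0$ of smooth vectors, stable under $\cG$ and $\T$, with the following properties.
\begin{enumerate}
\item[(H1)] $V_0\otimes\Eb$ is a direct sum of $\T$-eigenspaces, and each eigenspace is a direct sum of copies of one irreducible representation of $\cG$.
\item[(H2)] For open subgroups $H\subset K_m$ we have $\dim V^H/V_0^H=O(p^{-m}[K_2:H])$, uniformly in $m$ and $H$.
\end{enumerate}
\end{definition}
Condition (H2) is only there to accommodate the Eisenstein cohomology of modular curves. In all our other examples $V_0$ is the space of all smooth vectors.

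\begin{theorem}\label{rigid}
Let $(V,\T)$ be a Hecke representation. Let $N\subset V$ be a closed subspace which is stable under $\T$ and under an open subgroup of $\cG$. Then $N^\flat$ is stable under $\cG$.
\end{theorem}
\begin{proof}
Let $t\in\cT$ and put $N'=N\cap t^{-1}N$. Choose $c$ so that $K=K_c$ stabilises both $N$ and $t^{-1}N$. We will show that $r(N')=r(N)$.

Let $m$ be large and $\chi$ generic, and let $w\in((N\cap V_0)\otimes\Eb)^{J_m,\chi}$. Write $w=\sum w_i$ as a finite sum of $\T$-eigenvectors with distinct eigenvalues. Each $w_i$ lies in $(\T\otimes\Eb)w$, hence in $(N\otimes\Eb)^{J_m,\chi}$. By (H1) it lies in a sum of copies of a single irreducible representation. So Proposition \ref{local} gives $\xi_i\in\Eb[K]$ with
$$tw_i=\xi_iw_i\in N\otimes\Eb.$$
Thus $w\in N'\otimes\Eb$, and $(N\cap V_0)\langle m\rangle\subset N'\langle m\rangle$. By (H2),
$$\dim N'\langle m\rangle\ge\dim N\langle m\rangle-O(p^{-m}[K:H_m]).$$
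Since $\theta>0$, Lemma \ref{count} now gives $r(N')=r(N)$. So $N/N'$ is cotorsion.

The same argument, applied to $t^{-1}N$ and $t^{-1}$, shows that $t^{-1}N/N'$ is cotorsion. By \eqref{flat},
$$N^\flat=(N')^\flat=(t^{-1}N)^\flat=t^{-1}N^\flat.$$
So $N^\flat$ is $\cT$-stable. For any $g\in\cG$ the space $g^{-1}N$ also satisfies our hypotheses, so $N^\flat$ is stable under $g\cT g^{-1}$. These groups generate $\cG$.
\end{proof}

\begin{remark}
The theorem applies to the $p$-adic automorphic forms on any group which is compact at infinity and as in Section \ref{setup} at $p$, provided the unramified Hecke eigenvalues of an automorphic representation determine its component at $p$. An example is a totally definite unitary group in $n$ variables over $F\ne\Q$, quasi-split at all finite places and split above $p>n(n-1)/2$. Here (H1) follows from base change \cite[Corollaire 5.3]{Lab} and strong multiplicity one for isobaric representations \cite{JS}.
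\end{remark}

\subsection{Completed cohomology of Shimura curves}\label{cc}
Fix a tame level $U^p$ and write $M_{K'}=M(K'U^p)$. Let
$$V=E\otimes_\OO\varprojlim_s\varinjlim_{K'}H^1(M_{K'},\OO)/\varpi^s.$$
By \cite[\S2]{Eme} (see also \cite[\S4]{New}) this is an admissible Banach representation of $G(\Q_p)$ with a commuting action of $G_F$. Its smooth vectors are dense.

The groups $K_c$ act trivially on the finite set of components of the tower. Moreover the Lie algebra of $G(\Q_p)$ is semisimple, so has no cohomology in degrees $1$ and $2$ with finite-dimensional coefficients. For $K'$ open in $K_2$, Emerton's spectral sequence \cite[Corollary 2.2.18, Proposition 2.4.1]{Eme} therefore gives $G_F$-equivariant isomorphisms
\begin{equation}\label{control}
H^1(M_{K'},\WW_k)\xrightarrow{\ \sim\ }(V\otimes W_k)^{K'}.
\end{equation}

Put $V_0=\varinjlim_{K'}H^1_\cusp(M_{K'},E)$, and let $\T$ be generated by the $T_v$ for $v$ outside any finite set containing $p$ and the ramified places. Then (H1) follows from \eqref{decomp} and strong multiplicity one. For compact curves (H2) is trivial. For modular curves, $\dim V^H/V_0^H$ is at most the number of cusps of $M_H$, which is $O([K_m:H]p^{2m})$. So (H2) holds in this case too, and we obtain:

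\begin{corollary}\label{rigidcurve}
Let $N\subset V$ be a closed subspace which is stable under an open subgroup of $G(\Q_p)$ and under $T_v$ for almost all $v$. Then $N^\flat$ is stable under $G(\Q_p)$.
\end{corollary}

In the next statement, the completed cohomology of a totally definite quaternion algebra means the space of continuous $E$-valued functions on $G(\Q)\backslash G(\A_f)/U^p$.

\begin{corollary}\label{JL}
Let $D_1,D_2$ be quaternion algebras over $F$, split above $p$ and at no more than one infinite place. Let $V_1,V_2$ be their completed cohomologies, of any tame levels. A continuous linear map $V_1\to V_2$ which commutes with an open subgroup of $\PGL_2(F\otimes\Q_p)$ and with almost all $T_v$ commutes with $\PGL_2(F\otimes\Q_p)$.
\end{corollary}
\begin{proof}
By the classical Jacquet--Langlands correspondence and strong multiplicity one, $V_1\oplus V_2$ is a Hecke representation. We apply Theorem \ref{rigid} to the graph of the map. The graph is isomorphic to $V_1$ as a representation of some $K=K_c$, so it suffices to show that $V_1^\vee$ is torsion free over $\Lambda$.

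In the definite case $V_1^\vee$ is free. Otherwise it is a sum of modules $H_1(\Gamma,\Lambda)$, where $\Gamma$ is the fundamental group of a component of $M_K(\C)$, and $\Gamma$ is dense in $K$. If $\Gamma$ is free, $H_1(\Gamma,\Lambda)$ embeds in a free module. If the component is compact of genus $g$, it embeds in $P=\mathrm{coker}(\partial_2:\Lambda\to\Lambda^{2g})$. By Poincar\'e duality the transpose of $\partial_2$ has cokernel $H^2(\Gamma,\Lambda)=E$. So the kernel of the map from $P$ to its $\Lambda$-bidual is $\Ext^1_\Lambda(E,\Lambda)$. This vanishes, because $K$ is a Poincar\'e duality group of dimension $3d>1$ \cite{Laz}.
\end{proof}

\subsection{Completed cohomology relative to a point}\label{relative}
We now take $U=KU^p$ with $K=K_c$, and a non-CM point $x\in M_K(L)$. For $K'\subset K$ open let $Z_{K'}\cong K/K'$ be the fibre over $x$ in $M_{K'}$. There are exact sequences of torsion free $\OO$-modules
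$$0\to\mathscr C(K/K',\OO)/\OO\to H^1(M_{K'},Z_{K'};\OO)\to H^1(M_{K'},\OO)\to0.$$
We take the direct limit over $K'$, complete, and invert $p$. This gives an exact sequence of Banach representations of $K\times G_L$,
$$0\to\mathscr C(K,E)/E\to V_x\to V\to0.$$
The group $G_L$ acts on the first term through $\rho_{x,p}$. The actions of $G(\Q_p)$ and the Hecke operators on $V$ do not lift in any natural way to $V_x$, since they move the fibre.

For $\sigma\in G_F$ consider the element
$$z_\sigma=\sigma+\epsilon(\sigma)\sigma^{-1}\in\OO[G_F].$$
If $\sigma$ is a geometric Frobenius at a good place $v$, the Eichler--Shimura relation \cite[\S10.3]{Car1} says that $z_\sigma=T_v$ on $V$. By Chebotarev's theorem and continuity, every $z_\sigma$ commutes with $G_F$ on $V$.

Let $\sigma\in G_L$ and $\tau\in\ker\rho_{x,p}$. The operator $z_\sigma\tau-\tau z_\sigma$ on $V_x$ kills $\mathscr C(K,E)/E$ and induces zero on $V$. So it defines a continuous $K$-equivariant map
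$$\kappa_{\sigma,\tau}:V\longrightarrow\mathscr C(K,E)/E.$$

\begin{definition}
We let $N_x$ be the largest $G_F$-stable subspace of $V$ on which all the maps $\kappa_{\sigma,\tau}$ vanish.
\end{definition}
The space $N_x$ is the intersection of the $G_F$-translates of the kernels, so it is closed and $K$-stable. Being $G_F$-stable, it is also stable under the $T_v$. The next two lemmas compare it with the splitting of extensions.

\begin{lemma}\label{kernel}
Let $\pi$ have weight $k\ne(2,\dots,2)$, and let $w\in\pi^U$ satisfy $\AJ_x(w)=0$. Then \eqref{control} carries $w\otimes r_\pi$ into $(N_x\otimes W_k)^K\otimes\Eb$.
\end{lemma}
\begin{proof}
By hypothesis $R=w\otimes r_\pi$ lifts to an isomorphic $G_L$-subrepresentation $R'$ of $H^1(M_K,x;\WW_k)\otimes\Eb$. The operators $z_\sigma\tau-\tau z_\sigma$ kill $R$, so they kill $R'$. Pulling back along the tower gives a $G_L$-equivariant map $H^1(M_K,x;\WW_k)\to V_x\otimes W_k$ lifting \eqref{control}, with $G_L$ acting trivially on the factor $W_k$. Hence every $\kappa_{\sigma,\tau}\otimes1$ kills $R$. Since $R$ is $G_F$-stable, the lemma follows.
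\end{proof}

\begin{lemma}\label{split}
Let $K'\subset K$ be open, and let $R\subset(N_x\cap V_0)^{K'}$ be $G_F$-stable. Let $\widetilde R$ be its preimage in $H^1(M_{K'},Z_{K'};E)$. Then $\widetilde R\to R$ has a section which is equivariant for an open subgroup of $G_L$.
\end{lemma}
\begin{proof}
Let $C$ be the kernel of $\widetilde R\to R$. Let $A'$ be the product of $A_x$ and the Jacobians of the compactified components of $M_{K'}$. Choose a finite extension $L'/L$ over which $A'$, these components and the points of $Z_{K'}$ are defined, and for which $(*)$ holds. Then $G_{L'}$ acts trivially on $C$.

By Bogomolov's theorem \cite{Bog}, some $\tau\in G_{L'}$ acts on $V_pA'$ as a scalar $\lambda\ne1$. By $(*)$ we have $\rho_{x,p}(\tau)=1$. As $\tau$ acts on $R$ by $\lambda^{-1}$, its eigenspaces give a decomposition $\widetilde R=C\oplus R$. In this decomposition write
$$\sigma=\begin{pmatrix}1&b_\sigma\\0&r_\sigma\end{pmatrix}\qquad(\sigma\in G_{L'}).$$
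The space $\widetilde R$ embeds in $V_x$ and $\kappa_{\sigma,\tau}$ kills $R$, so $z_\sigma$ commutes with $\tau$ on $\widetilde R$. The off-diagonal block of $z_\sigma$ therefore vanishes:
$$b_\sigma\big(1-\epsilon(\sigma)r_\sigma^{-1}\big)=0.$$
If $\sigma$ is a geometric Frobenius at a good place of norm $q$, the eigenvalues of $\epsilon(\sigma)r_\sigma^{-1}$ have absolute value $q^{1/2}$ by Weil's theorem. So $b_\sigma=0$ for these $\sigma$, and by Chebotarev's theorem $b_\sigma=0$ for all $\sigma\in G_{L'}$.
\end{proof}

\begin{theorem}\label{cotorsion}
The representation $N_x$ is cotorsion.
\end{theorem}
\begin{proof}
Suppose not, and put $S=N_x^\flat\cap V_0$. This space is $G_F$-stable because $G_F$ commutes with $K$. It is $G(\Q_p)$-stable by Corollary \ref{rigidcurve}. It is infinite-dimensional by Lemma \ref{count} and (H2).

\emph{Step 1: an abelian variety.} For $K'\subset K$ open, let $X$ be the geometric component of $M_{K'}$ containing the image of $\tilde x$. Let $\overline X$ be its smooth compactification, with Jacobian $J$. Let $S_X$ be the image of $S^{K'}$ in $H^1(\overline X,E)=H^1(J,E)$. The number $h$ of components of $M_{K'}$ does not depend on $K'$, and $G_F$ permutes them transitively. So $\dim S_X\ge h^{-1}\dim S^{K'}$, and we may fix $K'$ with $\dim S_X>4$.

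The space $S_X$ is stable under an open subgroup of $G_F$. By Faltings' semisimplicity and isogeny theorems \cite{Fal}, we have $S_X=u^*H^1(J,E)$ for some $u\in\End(J_{\Fb})\otimes E$. Write $u=\sum_{i=1}^s a_iu_i$ with $u_i\in\End(J_{\Fb})$ and with the $a_i\in E$ linearly independent over $\Q$. Let $A\subset J^s$ be the image of $\varphi=(u_1,\dots,u_s)$. Then $\varphi^*H^1(A,E)$ contains $S_X$, so
$$\dim A\ge3.$$

\emph{Step 2: torsion relations.} Let $g$ lie in the image of $\SL_2(F\otimes\Q_p)$, and let $Y_g$ be the image of $\tilde xKg$ in $M_{K'}$. It is contained in $X$. Since $\tilde x$ has trivial stabiliser,
$$|Y_g|=[K:K\cap gK'g^{-1}],$$
which is unbounded as $g$ varies. We claim that $\varphi(y-y')$ is torsion for all $y,y'\in Y_g$.

Put $K''=K\cap gK'g^{-1}$. Right translation by $g$ gives a map $M_{K''}\to M_{K'}$ carrying $Z_{K''}$ onto $Y_g$. Pullback along it maps the extension
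\begin{equation}\label{Yext}
0\to\mathscr C(Y_g,E)/E\to H^1(M_{K'},Y_g;E)\to H^1(M_{K'},E)\to0
\end{equation}
to the corresponding extension for $(M_{K''},Z_{K''})$. On the last terms it is the action of $g$, so it maps $S^{K'}$ into $S^{K''}$. This is the point at which rigidity is used. On the first terms it is injective, and so it is split injective over a number field $L'$ over which the points of $Z_{K''}$ are rational.

By Lemma \ref{split}, after enlarging $L'$ the second extension splits over $S^{K''}$. Hence \eqref{Yext} splits over $S^{K'}$. Now \eqref{Yext} is pulled back from the component $X$, and $S^{K'}\to S_X$ has a Galois-equivariant section by semisimplicity. So $H^1(\overline X,Y_g;E)\to H^1(\overline X,E)$ splits over $S_X$.

For distinct $y,y'\in Y_g$, the quotient extension $H^1(\overline X,\{y,y'\};E)$ is, up to sign, dual to the Kummer extension of $P=y-y'\in J(L')$. So the Kummer class of $P$ maps to zero in $H^1(L',S_X^\vee)$. We may assume the $u_i$ are defined over $L'$. The endomorphism $u$ of $V_pJ\otimes E$ factors through $S_X^\vee$, so $uP\in J(L')\otimes E$ has trivial Kummer class. By the Mordell--Weil theorem the Kummer map is injective on $J(L')\otimes E$. Thus $\sum a_i\,u_i(P)=0$, and each $u_i(P)$ is torsion. This proves the claim.

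\emph{Step 3: conclusion.} A proper closed subset of $\overline X\times\overline X$ contains only $O(|Y|)$ points of any finite set of the form $Y\times Y$. So the union of the sets $Y_g\times Y_g$ is Zariski dense. By Step 2, torsion points are therefore dense in the irreducible subvariety
$$\Sigma=\{\varphi(y-y'):y,y'\in\overline X\}\subset A.$$
By Raynaud's theorem \cite{Ray}, $\Sigma$ is a translate of an abelian subvariety. It contains $0$ and generates $A$, so $\Sigma=A$. But $\dim\Sigma\le2$, contradicting Step 1.
\end{proof}

\section{Selmer groups}
\subsection{Algebraic vectors}
To return to classical weights we need to know that a cotorsion representation has few algebraic vectors.

\begin{lemma}\label{algebraic}
Let $N$ be a cotorsion admissible Banach representation of $K=K_c$, and put $n(k)=\dim\Hom_K(W_k,N)$.
\begin{enumerate}
\item We have $\sum_{\max k_i\le T}n(k)\dim W_k=O(T^{3d-1})$.
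\item If $p$ is odd and splits completely in $F$, then $n(k)=O(\dim W_k/\min_ik_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The sum is the dimension of the span $Y\subset N$ of all copies of the $W_k$ with $\max k_i\le T$. Put $\overline Y=(Y\cap N^0)/\varpi$, which embeds in $N^0/\varpi$. Let $j$ be minimal with $p^j\ge dT$. A unipotent element $u\in K$ satisfies $(u-1)^{dT}=0$ on $Y$, so $u^{p^j}$ acts trivially on $\overline Y$.

The kernel of the action on $\overline Y$ is thus a normal subgroup of $K$ containing the upper and lower unipotent matrices of level $p^{c+j}$. For $r\in p^{c+j}(\OO_F\otimes\Z_p)$ and $s=p^c$, it contains
$$\begin{pmatrix}1&0\\s&1\end{pmatrix}\begin{pmatrix}1&r\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-s&1\end{pmatrix}=\begin{pmatrix}1-rs&r\\-rs^2&1+rs\end{pmatrix}.$$
By the Iwahori factorisation it contains $\mathrm{diag}(1-rs,(1-rs)^{-1})$. So it contains $K_{2c+j}$, and Lemma \ref{harris} gives $\dim\overline Y=O(p^{j(3d-1)})=O(T^{3d-1})$.

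(2) Let $K_1\subset\SL_2(\Z_p)^d$ be the first congruence subgroup. Fu \cite[Theorem 1.4]{Fu} proves that, for a finitely generated torsion module $P$ over $\Z_p[[K_1]][1/p]$, the dimension of $H_0(K_1,P\otimes W_k)$ is bounded by a polynomial in $k$ of total degree at most $d-1$ and degree at most one in each variable. We apply this to the module induced from $N^\vee$ and use Frobenius reciprocity.
\end{proof}

\subsection{Injectivity of the Abel--Jacobi map}
Let $U\subset G(\A_f)$ be any compact open subgroup, and let $x\in M(U)(L)$ be a non-CM point. For $k\ne(2,\dots,2)$ put
$$h(k)=\sum_\pi\dim\pi^U,\qquad e(k)=\sum_\pi\dim\ker(\AJ_x|_{\pi^U}),$$
the sums being over $\pi$ of weight $k$. The usual dimension formula gives $h(k)=O(\dim W_k)$, and $h(k)\asymp\dim W_k$ once all the $k_i$ are large.

\begin{theorem}\label{main}
\begin{enumerate}
\item We have $\sum_{\max k_i\le T}e(k)\dim W_k=O(T^{3d-1})$.
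\item Among the $\pi$ with $\pi^U\ne0$ and $\max k_i\le T$, the proportion for which $\AJ_x$ is injective on $\pi^U$ tends to $1$ as $T\to\infty$. For these $\pi$,
$$\dim H^1_f(L,r_\pi^\vee\otimes W_k(x))\ge\dim\pi^U.$$
\item If $p$ is odd and splits completely in $F$, then $e(k)=O(\dim W_k/\min_ik_i)$. In particular $e(k)$ is bounded if $F=\Q$ and $p$ is odd.
\end{enumerate}
\end{theorem}
\begin{proof}
Shrinking $U$ and enlarging $L$ can only increase $e(k)$. So for (1) and (3) we may assume that $U=KU^p$, as in Section \ref{relative}. By \eqref{decomp} and Lemma \ref{kernel},
$$2e(k)\le\dim(N_x\otimes W_k)^K=\dim\Hom_K(W_k,N_x).$$
Now (1) and (3) follow from Theorem \ref{cotorsion} and Lemma \ref{algebraic}.

For (2), the numbers $\dim\pi^U$ are bounded in terms of $U$, so there are $\gg T^{2d}$ representations in question. Let $\eta>0$. The weights with $\min k_i<\eta T$ account for $O(\eta T^{2d})$ of them. By (1), the remaining weights contain $O(\eta^{-d}T^{2d-1})$ representations for which $\AJ_x$ is not injective. Letting $T\to\infty$ and then $\eta\to0$ proves the first assertion. The second follows from Proposition \ref{selmer}.
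\end{proof}

We finish with the case of modular curves. For a cuspidal eigenform $f$ of level one and weight $k$, let $V_f$ be Deligne's representation over $\Eb$, normalised to have determinant $\epsilon^{k-1}$.

\begin{corollary}\label{ell}
Let $A$ be an elliptic curve without geometric complex multiplication over a number field $L$, with a cyclic $L$-rational isogeny of degree $n\ge1$. Let $p$ be odd. There is a constant $C$ such that, in every weight $k$, all but at most $C$ normalised cuspidal eigenforms $f$ of level one satisfy
$$\dim H^1_f\big(L,V_f\otimes\Sym^{k-2}(V_pA)(1)\big)\ge\#\{\text{divisors of }n\}.$$
\end{corollary}
\begin{proof}
Take $D=M_2(\Q)$, let $U$ be the image of $U_0(n)$, and let $x\in Y_0(n)(L)$ be the point given by the isogeny. Then $W_k(x)=\Sym^{k-2}(V_pA)(1-k/2)$. If $\pi$ is generated by $f$, then $r_\pi^\vee=V_f(k/2)$, and $\pi^U$ has the basis of oldforms $f(mz)$ with $m\mid n$. Now apply Theorem \ref{main}(3) and Proposition \ref{selmer}.
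\end{proof}

\begin{remark}
The representations $\mathcal V=V_f\otimes\Sym^{k-2}(V_pA)(1)$ are irreducible. Indeed, by theorems of Ribet and Serre the algebraic monodromy groups of $V_f$ and $V_pA$ each contain $\SL_2$. Their adjoint representations have different Hodge--Tate weights, so the joint monodromy group contains $\SL_2\times\SL_2$.

Now let $L=\Q$. At each finite place the Weil--Deligne representation of $V_f$ is unramified, and $W_k(x)$ is self-dual with trivial determinant. So the local root number of $\mathcal V$ is $1$. At infinity the parameter is the sum of the inductions of $(z/|z|)^{2j-1}$ for $1\le j\le k-1$, which have root numbers $(-1)^j$. The global root number is therefore $(-1)^{k/2}$.

For $4\mid k$ we thus have a family, unramified outside a fixed finite set and with root number $+1$, almost all of whose members have non-zero Selmer group. The Bloch--Kato conjecture then predicts that almost all of their $L$-functions vanish to order at least two at the centre; we do not prove this. Any non-CM rational point on the genus zero curve $Y_0(12)$ gives such a family over $\Q$ in which almost all Selmer ranks are at least $6$.
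\end{remark}

\end{document}
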